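\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\oo}{\mathfrak{o}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cp}{Cap}

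\begin{document}
\title[Borel subgroups of simple groups over local fields]{Determining dense Borel subgroups of positive dimension in simple groups over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E20, 22E35, 28A78, 20G25, 11B30}
\keywords{Erd\H{o}s--Volkmann problem, Hausdorff dimension, Lie groups over local fields}

\begin{abstract}
The Erd\H{o}s--Volkmann problem on dense measurable subgroups of intermediate Hausdorff dimension was solved for simple real Lie groups by de Saxc\'e. We solve it over non-archimedean local fields. In a Lie group with absolutely simple Lie algebra, in any characteristic, a dense Borel measurable subgroup of positive dimension is the whole group. This covers all simple $p$-adic Lie groups. We deduce that Zariski dense Borel measurable subgroups of positive dimension in the corresponding algebraic groups are closed, and we extend the $p$-adic result to perfect Lie algebras.
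\end{abstract}
\maketitle

\section{Introduction}
Erd\H{o}s and Volkmann \cite{EV} constructed Borel subgroups of $\mathbb R$ of every Hausdorff dimension between $0$ and $1$. (Throughout, ``Borel'' means Borel measurable.) Edgar and Miller \cite{EM} and Bourgain \cite{Bourgain} showed that Borel subrings cannot have intermediate dimension. For dense subgroups of a real Lie group, the answer depends on the group. All dimensions occur in nilpotent groups \cite{SaxceNil}. Only zero and the full dimension occur in $\mathrm{SU}(2)$, by Lindenstrauss and de Saxc\'e \cite{LS}, and in every connected simple real Lie group, by de Saxc\'e \cite{SaxceDuke}. Over non-archimedean fields, closed subgroups have been studied in depth \cite{BS,Pink}, and nilpotent $p$-adic groups are discussed in \cite{SaxceNil}. To our knowledge, the problem for non-closed subgroups of simple groups has remained open, both over $\Q_p$ and in positive characteristic.

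We solve this problem for all Lie groups with absolutely simple Lie algebra over a non-archimedean local field $K$: a dense subgroup that contains a Borel set of positive dimension is the whole group (Theorem~\ref{thm:main}). For an algebraic group $\bG$ with such a Lie algebra, it follows that a Zariski dense Borel subgroup of $\bG(K)$ either has dimension zero or is closed, of dimension $\dim\bG/[K:F]$ for a closed subfield $F$ (Theorem~\ref{thm:zariski}). We also treat all $p$-adic Lie groups with perfect Lie algebra (Theorem~\ref{thm:perfect}); an extension of this kind was proposed for real groups in \cite{HS}. We do not treat algebraic groups in characteristic $p$ whose Lie algebra is not simple, and for some of them the statement is false (Remark~\ref{rem:pgl}).

The proof uses several earlier methods. We flatten measures by convolution, following Bourgain and Gamburd \cite{BG}. From \cite{SaxceDuke} we take the plan of inserting group elements between the factors and of avoiding the elements that obstruct flattening by means of a finite family of words. The last step is the multiplicity argument of \cite{SX}; see \cite{SaxceGap} for Fourier methods in the real problem. In \cite{SaxceDuke}, the obstructing elements are controlled by neighborhoods of Lie subgroups, and the $p$-adic sum-product theorems of \cite{BG,SG} concern characteristic zero. In characteristic $p$ there is no exponential map, and $K$ has a continuum of closed subfields of finite index, which do give subgroups of intermediate dimension. We handle this with a quantitative form of the elimination argument of \cite{EM} (see \cite{BKT} for finite fields) in which just three scalars exclude all subfields. These scalars are obtained from finitely many elements that almost normalize an approximate subgroup. No sum-product or product theorem is assumed.

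Section~\ref{sec:basic} fixes notation and states the results that we quote. Section~\ref{sec:main} contains the three theorems and their proofs.

\section{Basic definitions and facts}\label{sec:basic}
\subsection{Lie groups over local fields}
Let $K$ be a non-archimedean local field of any characteristic, with valuation ring $\oo$, uniformizer $\varpi$, residue field of order $q$, valuation $v$, and absolute value $|x|=q^{-v(x)}$. The valuation of a vector or a matrix is the least valuation of its entries. We fix an additive character $\psi$ of $K$ that is trivial on $\oo$ and non-trivial on $\varpi^{-1}\oo$.

\begin{definition}
A \emph{Lie group over $K$} is a second countable $K$-analytic group. A Lie algebra is \emph{absolutely simple} if it is non-abelian and is simple over the algebraic closure of $K$.
\end{definition}

Let $G$ be a Lie group over $K$ of dimension $d$, with Lie algebra $\g$. By \cite[Part~II, Chapters~IV and~V]{Serre}, $G$ has an open subgroup $\Gamma_1$ that can be identified with $(\varpi\oo)^d$, the multiplication being a formal group law over $\oo$. Then $\g=K^d$, and $\Lambda=\oo^d$ is stable under the bracket and under $\Ad(\Gamma_1)$. We also regard elements of $\Gamma_1$ as vectors, so the identity element $1$ is the zero vector. The sets $\Gamma_n=\varpi^n\Lambda$, $n\ge1$, are normal subgroups of $\Gamma_1$, and their cosets are the additive cosets. For $x,y\in\Gamma_n$ and $g\in\Gamma_1$,
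\begin{equation}\label{eq:linear}
xy\equiv x+y,\qquad gxg^{-1}\equiv\Ad(g)x,\qquad \Ad(x)\equiv I+\ad(x)\pmod{\varpi^{2n}}.
\end{equation}
We write $\cE=\End_\oo(\Lambda)$.

Suppose that $\g$ is absolutely simple. Then we can fix an integer $c\ge1$ such that $v(\ad x)<v(x)+c$ for all $x\neq0$ and the $\oo$-span of $[\Lambda,\Lambda]$ contains $\varpi^c\Lambda$. We set $\Gamma=\Gamma_c$. Applying \eqref{eq:linear} to $y^{-1}y'$ gives
\begin{equation}\label{eq:lip}
v\big(\Ad(y)-\Ad(y')\big)\le v(y-y')+c,\qquad y,y'\in\Gamma.
\end{equation}

The next result is needed only in Section~\ref{sec:zariski}.

\begin{theorem}[{\cite[Theorem~0.7]{Pink}}]\label{thm:pink}
Let $\bG$ be a connected absolutely simple adjoint group over $K$ with irreducible adjoint representation. Every compact Zariski dense subgroup of $\bG(K)$ is an open subgroup of $\bG_0(F)$ for some closed subfield $F\subset K$ and some model $\bG_0$ of $\bG$ over $F$.
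\end{theorem}

\subsection{Hausdorff dimension and measures}
Hausdorff dimension in a Lie group over $K$ is computed in charts, for the metric $q^{-v(x-y)}$. It is independent of the charts and invariant under translations, and $G$ has dimension $d$. A \emph{Souslin set} is a continuous image of a Borel subset of a Polish space. In particular, Borel sets are Souslin.

\begin{definition}
Let $\kappa>0$ and let $m\ge1$ be an integer. A Borel probability measure on $\Gamma$ or on $\oo^D$ is \emph{$(\kappa,m)$-diffuse} if, for all $j\ge0$, every ball of radius $q^{-j}$ has mass at most $q^{m-\kappa j}$.
\end{definition}

On $\Gamma$, this property is preserved by convolution with any probability measure.

\begin{theorem}[{Frostman's lemma, \cite{Howroyd}, \cite[Chapter~8]{Mattila}}]\label{thm:frostman}
A Souslin subset of $\oo^d$ of positive Hausdorff dimension contains the support of a $(\kappa,m)$-diffuse measure for some $\kappa$ and $m$.
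\end{theorem}

We will also use the following facts \cite[9.9, 9.10, 14.12, 21.6]{Kechris}. A non-meager Souslin subgroup of a Polish group is open. A homomorphism of Polish groups whose graph is Souslin is continuous.

\subsection{Approximate subgroups}
Norms and convolutions on finite groups refer to counting measure. For a probability measure $\mu$ on $\Gamma$ and $n\ge c$, let $\|\mu\|_{(n)}$ be the $\ell^2$-norm of its image on $\Gamma/\Gamma_n$. By Young's inequality, convolution with a probability measure on either side does not increase this norm.

\begin{definition}
A subset $A$ of a group is a \emph{$T$-approximate subgroup} if $A=A^{-1}$ and $A^2=AA$ is covered by at most $T$ left translates of $A$.
\end{definition}

\begin{theorem}[{Balog--Szemer\'edi--Gowers theorem, \cite[Section~5]{Tao}}]\label{thm:bsg}
There is an absolute constant $C$ with the following property. Let $T\ge2$, and let $B,B'$ be non-empty subsets of a finite group with $|B|=|B'|$ and $\|1_B*1_{B'}\|_2^2\ge|B|^3/T$. Then there exist a $T^C$-approximate subgroup $A$ and elements $x,y$ such that
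\[
|A|\le T^C|B|,\qquad |B\cap xA|\ge T^{-C}|B|,\qquad |B'\cap Ay|\ge T^{-C}|B|.
\]
\end{theorem}

\begin{lemma}[{Ruzsa's covering lemma, \cite[Section~3]{Tao}}]\label{lem:ruzsa}
If $A,Z$ are finite non-empty subsets of a group and $|AZ|\le T|Z|$, then $A$ is covered by at most $T$ left translates of $ZZ^{-1}$.
\end{lemma}

\section{Subgroups of positive dimension}\label{sec:main}
\begin{theorem}\label{thm:main}
Let $G$ be a Lie group over $K$ with absolutely simple Lie algebra. If a dense subgroup $H\subset G$ contains a Souslin set of positive Hausdorff dimension, then $H=G$.
\end{theorem}

Until the end of Section~\ref{sec:dense}, $G$ is as in this theorem. We proceed as follows.
\begin{enumerate}
\item In Section~\ref{sec:prep}, we prove a bounded generation result for subsets of $\oo$.
\item In Section~\ref{sec:generic}, we show that suitable conjugates of sufficiently many small elements of $G$ supply the three scalars that this result requires.
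\item In Section~\ref{sec:generation}, we deduce bounded generation in $G$.
\item In Sections~\ref{sec:flatten} and~\ref{sec:dense}, we construct a measure on $H$ with a square integrable density, which proves Theorem~\ref{thm:main}.
\item Sections~\ref{sec:zariski} and~\ref{sec:perfect} treat Zariski dense subgroups and perfect $p$-adic groups.
\end{enumerate}

\subsection{Preparation}\label{sec:prep}
The first lemma is a version of the averaging argument behind Marstrand's projection theorem.

\begin{lemma}\label{lem:cover}
Let $X\subset\oo$ be compact, suppose that $X^D\subset\oo^D$ carries a $(\kappa,m)$-diffuse measure $\lambda$, and let $s=\lceil2/\kappa\rceil$. Then there exist $b_1,\dots,b_{sD}\in\oo$ such that
\[
\varpi^{(s+1)m}\oo\subset b_1(X-X)+\dots+b_{sD}(X-X).
\]
\end{lemma}
\begin{proof}
For $\beta\in\oo^D$ and $\xi\in K/\oo$, set $f(\beta,\xi)=\big|\int\psi(\xi\,\beta\cdot x)\,d\lambda(x)\big|^2$. If $v(\xi)=-j<0$, then the mean of $f(\beta,\xi)$ over $\beta$ is
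\[
(\lambda\times\lambda)\{(x,x'):v(x-x')\ge j\}\le q^{m-\kappa j}.
\]
Let $a=(s+1)m$. Averaging over $s$ independent vectors, we find $\beta_1,\dots,\beta_s$ with
\[
\sum_{v(\xi)<-a}\ \prod_{i=1}^sf(\beta_i,\xi)\le\sum_{j>a}q^jq^{sm-2j}\le q^{-m}\le\frac12.
\]
The products on the left are Fourier coefficients of the law of $\sum_i\beta_i\cdot(x_i-x_i')$, where all $x_i,x_i'$ are independent with law $\lambda$. This law therefore has a continuous density on $\oo$. At a point of $\varpi^a\oo$, the terms of its Fourier series with $v(\xi)\ge-a$ are non-negative, and the term $\xi=0$ equals $1$. So the density is at least $1/2$ there, and $\varpi^a\oo$ lies in the support. Since $X$ is compact, we can take the coordinates of the $\beta_i$ as $b_1,\dots,b_{sD}$.
\end{proof}

\begin{definition}
A triple $(e_0,e_1,e_2)\in K^3$ is \emph{generating} if $e_0\ne0$, the ratio $\tau_1=e_1/e_0$ is a uniformizer, and $\tau_2=e_2/e_0$ is a unit whose residue generates the multiplicative group of the residue field.
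\end{definition}

This condition is open, is invariant under scaling the triple, and implies that $\Z[\tau_1,\tau_2]$ is dense in $\oo$. For $X\subset\oo$, let $\langle X\rangle_l$ be the set of sums of at most $l$ terms $\pm x_1\cdots x_i$, with $1\le i\le l$ and $x_1,\dots,x_i\in X$.

\begin{proposition}\label{prop:ring}
Given $\kappa$ and $D$, there is an integer $C$ with the following property. Let $X\subset\oo$ be compact. Suppose that $X^D$ carries a $(\kappa,m)$-diffuse measure and that $X$ contains a generating triple with $v(e_0)\le m$. Then, for some integer $a$ with $m\le a\le Cm$,
\[
\varpi^a\oo\subset\langle X\rangle_C+\varpi^{4a}\oo.
\]
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:cover}, there is an inclusion
\begin{equation}\label{eq:cover}
\varpi^a\oo\subset b_1\langle X\rangle_l+\dots+b_r\langle X\rangle_l,\qquad b_i\in\oo,
\end{equation}
with $(r,l,a)=(sD,2,(s+1)m)$. Suppose that $\sum_ib_iy_i=0$, where all $y_i\in\langle X\rangle_{3l}$ and one of them, say $y_r$, has valuation less than $5a$. The identity
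\[
y_r\sum_{i\le r}b_ix_i=\sum_{i<r}b_i(y_rx_i-y_ix_r)
\]
then gives \eqref{eq:cover} with $(r-1,6l^2,6a)$ in place of $(r,l,a)$. As \eqref{eq:cover} is impossible for $r=0$, after fewer than $sD$ such steps we reach an inclusion \eqref{eq:cover} for which
\begin{equation}\label{eq:indep}
\sum_ib_iy_i=0,\quad y_i\in\langle X\rangle_{3l}\qquad\Longrightarrow\qquad y_1,\dots,y_r\in\varpi^{5a}\oo.
\end{equation}
Here $a\ge m$, and both $l$ and $a/m$ are bounded in terms of $\kappa$ and $D$.

For $z\in\varpi^a\oo$, write $z=\sum b_ix_i$ with $x_i\in\langle X\rangle_l$, and let $\pi(z)$ be the class of $(x_1,\dots,x_r)$ modulo $\varpi^{4a}$. By \eqref{eq:indep}, $\pi$ is well defined and additive. Let $j\in\{1,2\}$, and write $\tau_jz=\sum b_ix_i'$ in the same way. Then $\sum b_i(e_0x_i'-e_jx_i)=0$, so \eqref{eq:indep} gives
\[
v(x_i'-\tau_jx_i)\ge5a-v(e_0)\ge4a.
\]
Thus $\pi$ is $\Z[\tau_1,\tau_2]$-linear. In particular, it vanishes on $\tau_1^{4a}\varpi^a\oo$. Since $\oo=\Z[\tau_1,\tau_2]+\tau_1^{4a}\oo$, it is $\oo$-linear.

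Now take $z=\varpi^a$. Since all $b_i\in\oo$, some $x_i$ has $v(x_i)\le a$. For each $t\in\oo$, the $i$th coordinate of $\pi(tz)=t\pi(z)$ shows that $tx_i\in\langle X\rangle_l+\varpi^{4a}\oo$.
\end{proof}

\subsection{Tuples in general position}\label{sec:generic}
A \emph{monomial} in a family of operators is a non-empty product of them.

\begin{definition}\label{def:admissible}
A tuple $(x_1,\dots,x_k)$ in $\g$ is \emph{admissible} if the operators $U_i=\ad x_i$ satisfy the following conditions.
\begin{enumerate}
\item The monomials in the $U_i$ span $\End_K(\g)$.
\item There are expressions $P_0,P_1,P_2$ whose values form a generating triple. Each is an integer combination of products of four traces of monomials, and all three are homogeneous of the same multidegree in $U_1,\dots,U_k$.
\end{enumerate}
\end{definition}

Admissibility is an open condition. It is preserved by permuting the entries and by adding further entries.

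\begin{lemma}\label{lem:orbit}
For every non-zero $x\in\g$, some tuple of elements of $\Ad(\Gamma)x$ is admissible.
\end{lemma}
\begin{proof}
By \eqref{eq:linear}, the span of $\Ad(\Gamma)x$ is an ideal, so it equals $\g$. Set $M_g=\ad(\Ad(g)x)$. By absolute simplicity and Burnside's theorem, the monomials in the $M_g$, $g\in\Gamma$, span $\End_K(\g)$.

Since $Kx$ is not an ideal, there is $z\in\g$ such that $M=\ad x$ and $M'=\ad[z,x]$ are linearly independent. The trace form on $\End_K(\g)$ is non-degenerate, so there are monomials $N,N'$ in the $M_g$ with
\[
\tr(M'N)\tr(MN')-\tr(MN)\tr(M'N')\ne0.
\]
Exchanging them if necessary, we assume that $\tr(MN')\neq0$. Set $\alpha(g)=\tr(M_gN)$ and $\beta(g)=\tr(M_gN')$. The function $\alpha/\beta$ is analytic near $1$, and its derivative at $1$ in the direction $z$ is non-zero. Its values therefore cover a neighborhood of $\alpha(1)/\beta(1)$. Choose $h_0,h_1,h_2\in\Gamma$ with $\beta(h_i)\neq0$ such that the differences
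\[
\varepsilon_i=\frac{\alpha(h_i)}{\beta(h_i)}-\frac{\alpha(1)}{\beta(1)},\qquad i=0,1,2,
\]
form a generating triple. Then so do the elements
\[
P_i=\big(\alpha(h_i)\beta(1)-\alpha(1)\beta(h_i)\big)\prod_{j\ne i}\beta(h_j)
=\varepsilon_i\,\beta(1)\beta(h_0)\beta(h_1)\beta(h_2).
\]
Form a tuple by listing, as separate entries, $x$, the three vectors $\Ad(h_i)x$, the vectors giving the factors of $N$, those giving the factors of $N'$, and a basis of $\g$ contained in $\Ad(\Gamma)x$. Each $P_i$ has degree $1$ in each of the first four entries and in each factor of $N$, degree $3$ in each factor of $N'$, and degree $0$ in the rest. The tuple is admissible.
\end{proof}

Let $\Sigma=\Lambda\setminus\varpi\Lambda$, a compact set stable under $\Ad(\Gamma)$. For $1\neq u\in\Gamma$, write $\bar u=\varpi^{-v(u)}u\in\Sigma$.

\begin{proposition}\label{prop:generic}
There exist integers $k$, $C_1$, and $c_1\ge c$, and a set $\cK\subset\Sigma^k$, with the following properties.
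\begin{enumerate}
\item The set $\cK$ is a union of residue classes modulo $\varpi^{c_1}$. For every $(x_i)\in\Sigma^k$, there is $(g_i)\in\Gamma^k$ with $(\Ad(g_i)x_i)\in\cK$.
\item Suppose that $u_1,\dots,u_k\in\Gamma$ satisfy
\begin{equation}\label{eq:generic}
c_1\le v(u_i)\le m\quad\text{for all }i,\qquad(\bar u_1,\dots,\bar u_k)\in\cK.
\end{equation}
Among the monomials of length at most $C_1$ in the operators $\Ad(u_i)-I$, there are $d^2$ whose $\oo$-span contains $\varpi^{C_1m}\cE$. Moreover, there is a generating triple with $v(e_0)\le C_1m$ in which each $e_j$ is a signed sum of at most $C_1$ products of four traces of such monomials.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:orbit} and openness, each $x\in\Sigma$ has a neighborhood $W_x$ and elements $g_1,\dots,g_{k_x}\in\Gamma$ such that $(\Ad(g_i)x_i)$ is admissible for all $x_1,\dots,x_{k_x}\in W_x$. Cover $\Sigma$ by finitely many $W_x$, and let $k$ be the sum of the corresponding $k_x$. Every $k$-tuple has at least $k_x$ entries in one of these $W_x$. So every $\Gamma^k$-orbit in $\Sigma^k$ contains an admissible tuple.

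Let $\cK_n$ be the union of the classes modulo $\varpi^n$ in $\Sigma^k$ that consist of admissible tuples. The open sets $\Gamma^k\cK_n$ increase and cover $\Sigma^k$, so one of them equals $\Sigma^k$. For this $n$, let $\cK=\cK_n$. Then (1) holds for every $c_1\ge n$.

At each $(x_i)\in\cK$, choose $d^2$ monomials that form a basis of $\End_K(\g)$, and choose $P_0,P_1,P_2$ as in Definition~\ref{def:admissible}. Evaluate them at an arbitrary tuple $(U_i)\in\cE^k$ near $(\ad x_i)$. The valuations of $P_0$ and of the determinant of the chosen monomials, relative to an $\oo$-basis of $\cE$, do not change, and the triple remains generating. Since $\cK$ is compact, finitely many choices serve all tuples $(U_i)$ congruent modulo $\varpi^{c_1}$ to some $(\ad x_i)$ with $(x_i)\in\cK$, if $c_1$ is large.

By \eqref{eq:linear} and \eqref{eq:generic}, this applies to $U_i=\varpi^{-v(u_i)}(\Ad(u_i)-I)$. Replacing $U_i$ by $\Ad(u_i)-I$ multiplies each monomial by a power of $\varpi$ with exponent $O(m)$. By homogeneity, it multiplies $P_0,P_1,P_2$ by one and the same such power. Together with Cramer's rule, this proves (2).
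\end{proof}

\begin{definition}
We fix the data of Proposition~\ref{prop:generic}. A tuple satisfying \eqref{eq:generic} is called \emph{$m$-generic}.
\end{definition}

\subsection{Bounded generation}\label{sec:generation}
For $Y\subset\Gamma$, we write $Y^j$ for the set of products of $j$ elements of $Y$.

\begin{proposition}\label{prop:generation}
Given $\kappa>0$, there is an integer $C_2$ such that, for every integer $L\ge1$, there is $j=j(G,\kappa,L)$ with the following property. Let $Y=Y^{-1}\subset\Gamma$ be a compact set that contains $1$, contains an $m$-generic tuple, and carries a $(\kappa,m)$-diffuse measure. Then
\[
\Gamma_{C_2m}\subset Y^j\,\Gamma_{Lm}.
\]
\end{proposition}
\begin{proof}
Implied constants depend only on $G$ and $\kappa$. Let $\lambda$ be the given measure and let $D=d^2$. Let $R_i\subset\cE$ be the set of sums of at most $i$ terms $\pm\Ad(y)$, $y\in Y^i$. Proposition~\ref{prop:generic} provides $M_1,\dots,M_D\in R_{O(1)}$, whose $\oo$-span contains $\varpi^{C_1m}\cE$, and a generating triple $(e_0,e_1,e_2)$.

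\emph{Step 1: a set of scalars.} For every $B\in\cE$, we have $\min_iv(\tr(BM_i))\le v(B)+C_1m$. In particular, we may assume that $v(\tr M_1)\le C_1m$. Define
\[
\Phi\colon Y\to\oo^D,\qquad\Phi(y)=\big(\tr(\Ad(y)M_i)\tr(M_1)\big)_{1\le i\le D}.
\]
By \eqref{eq:lip}, $v(\Phi(y)-\Phi(y'))\le v(y-y')+O(m)$. Hence $\Phi_*\lambda$ is $(\kappa,O(m))$-diffuse. Let $X$ be the compact set consisting of $e_0,e_1,e_2$ and all coordinates of points of $\Phi(Y)$. Each element of $X$ is a signed sum of $O(1)$ products of one or two scalars of the form $\tr(r)\tr(r')$, with $r,r'\in R_{O(1)}$.

\emph{Step 2: from scalars to operators.} We use the absorption of traces by the Capelli polynomial (see \cite{Razmyslov}),
\[
\Cp(x_1,\dots,x_D;y_0,\dots,y_D)=\sum_{\sigma\in S_D}\operatorname{sgn}(\sigma)\,y_0x_{\sigma(1)}y_1\cdots x_{\sigma(D)}y_D.
\]
It is multilinear, and alternating in $x_1,\dots,x_D$. The operator $x\mapsto rxr'$ on the $D$-dimensional space $\End_K(\g)$ has trace $\tr(r)\tr(r')$. Therefore,
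\begin{equation}\label{eq:capelli}
\tr(r)\tr(r')\Cp(x_1,\dots,x_D;y)=\sum_{i=1}^D\Cp(x_1,\dots,rx_ir',\dots,x_D;y).
\end{equation}
If $x_1,\dots,x_D$ are all the matrix units, one can choose matrix units $y_i$ so that exactly the term $\sigma=1$ is non-zero. So $\Cp$ takes a value of valuation $0$ on $\cE$. By multilinearity, some value $Q$ of $\Cp$ at arguments taken from $M_1,\dots,M_D$ has $v(Q)\le(2D+1)C_1m$. The $\oo$-span of the operators $M_iQM_l$ contains $\varpi^{2C_1m+v(Q)}\cE$.

Choose an integer $m'$ with $m\le m'=O(m)$ such that this span contains $\varpi^{m'}\cE$ and Proposition~\ref{prop:ring} applies to $X$ with $m'$ in place of $m$. Let $a\ge m'$ and $C$ be given by that proposition. Repeated use of \eqref{eq:capelli} shows that $tQ\in R_{O(1)}$ for all $t\in\langle X\rangle_C$. Every element of $\varpi^{2a}\cE$ has the form $\sum t_{il}M_iQM_l$ with $t_{il}\in\varpi^a\oo$, and each $t_{il}$ is congruent modulo $\varpi^{4a}$ to an element of $\langle X\rangle_C$. With $b=2a$, we obtain
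\begin{equation}\label{eq:window}
\varpi^b\cE\subset R_{j_0}+\varpi^{2b}\cE,\qquad j_0=O(1),\quad m\le b=O(m).
\end{equation}

\emph{Step 3: from operators to the group.} Some coset of $\Gamma_{2b}$ has $\lambda$-mass at least $q^{-2bd}$, while every coset of $\Gamma_n$ has smaller mass if $\kappa n>m+2bd$. So there is $w\in Y^2$ with $2b\le v(w)=O(m)$.

We claim that, whenever $w\in Y^i$ and $\ell=v(w)$ satisfies $2b\le\ell<\infty$,
\begin{equation}\label{eq:layer}
\Gamma_{\ell+b}\subset Y^{j_0(i+2j_0)}\,\Gamma_{\ell+2b}.
\end{equation}
Indeed, let $z\in\Gamma_{\ell+b}$. Then $z=Bw$ for some $B\in\varpi^b\cE$. By \eqref{eq:window}, $B\equiv\sum_s\epsilon_s\Ad(y_s)$ modulo $\varpi^{2b}$, with at most $j_0$ terms, $\epsilon_s=\pm1$, and $y_s\in Y^{j_0}$. Since $2\ell\ge\ell+2b$, \eqref{eq:linear} gives
\[
\prod_sy_sw^{\epsilon_s}y_s^{-1}\equiv\sum_s\epsilon_s\Ad(y_s)w\equiv z\pmod{\varpi^{\ell+2b}},
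\]
which proves \eqref{eq:layer}. In particular, $Y^{j_0(i+2j_0)}$ contains an element of valuation exactly $\ell+b$, to which the claim applies again. Starting from $w\in Y^2$ and using the claim $L$ times, we get $\Gamma_{\ell+b}\subset Y^j\Gamma_{\ell+(L+1)b}$, with $j$ depending only on $j_0$ and $L$. It remains to note that $\ell+b=O(m)$ and $b\ge m$.
\end{proof}

\subsection{Flattening of measures}\label{sec:flatten}
We first describe the elements $g$ for which $\mu*\delta_g*\mu$ is not much flatter than $\mu$. They correspond to the ``troublemakers'' of \cite[Section~3]{SaxceDuke}. The description below holds in any finite group.

\begin{lemma}\label{lem:classes}
There is an absolute constant $C_0$ with the following property. Let $\mu$ be a probability measure on a finite group, and let $T\ge2$. The set
\[
\Omega=\{g:\|\mu*\delta_g*\mu\|_2\ge\|\mu\|_2/T\}
\]
is a union of at most $T^{C_0}$ classes such that, for each class $\Omega'$, there is a $T^{C_0}$-approximate subgroup $A$ satisfying:
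\begin{enumerate}
\item $|A|\le T^{C_0}\|\mu\|_2^{-2}$, and $\mu(xA)\ge T^{-C_0}$ for some $x$;
\item for every $u\in\Omega'\Omega'^{-1}$, the set $Au$ is covered by at most $T^{C_0}$ left translates of $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Implied constants are absolute, and we may assume that $\Omega\ne\emptyset$. Let $N=\|\mu\|_2^{-2}$ and
\[
B=\{x:(100T^2N)^{-1}\le\mu(x)\le10T/N\}.
\]
The part of $\mu$ below this range has $\ell^2$-norm at most $\|\mu\|_2/(10T)$, and the part above it has mass at most $1/(10T)$. By Young's inequality, for $g\in\Omega$,
\[
\|(\mu1_B)*\delta_g*(\mu1_B)\|_2\ge\|\mu\|_2/(2T),\qquad\text{so}\qquad\|1_B*1_{gB}\|_2^2\ge T^{-O(1)}N^3.
\]
The last norm squared is at most $|B|^3$, and so $T^{-O(1)}N\le|B|\le100T^2N$. Theorem~\ref{thm:bsg} gives a $T^{O(1)}$-approximate subgroup $A_g$ with $|A_g|\le T^{O(1)}N$, and elements $x_g,y_g$, such that
\[
D_g=(B\cap x_gA_g)\times(B\cap g^{-1}A_gy_g)
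\]
has density at least $\rho=T^{-O(1)}$ in $B\times B$. In particular, each $A_g$ satisfies (1).

Choose a maximal family $g_1,\dots,g_t\in\Omega$ for which the pairwise intersections of the $D_{g_i}$ have density at most $\rho^2/2$. Let $\sigma\ge t\rho$ be the sum of the densities of the $D_{g_i}$. The Cauchy--Schwarz inequality gives $\sigma^2\le\sigma+t^2\rho^2/2\le\sigma+\sigma^2/2$, so $t\le2/\rho$. Let the $i$th class consist of those $g\in\Omega$ for which $D_g\cap D_{g_i}$ has density greater than $\rho^2/2$. By maximality, the classes cover $\Omega$.

Fix $i$, let $A=A_{g_i}$, and let $g$ lie in the $i$th class. Write $D_g\cap D_{g_i}=Z_1\times Z_2$. Both factors have at least $T^{-O(1)}N$ elements, and
\[
Z_1^{-1}Z_1\subset A_g^2\cap A^2,\qquad Z_2Z_2^{-1}\subset g^{-1}A_g^2g\cap g_i^{-1}A^2g_i.
\]
Write $A'\sim A''$ if each of these sets is covered by $T^{O(1)}$ left translates of the other. For $Z=A_g^2\cap A^2$, we have $|A_gZ|\le|A_g^3|\le T^{O(1)}|Z|$. By Lemma~\ref{lem:ruzsa}, $A_g$ is covered by $T^{O(1)}$ left translates of $A^4$, and hence of $A$. By symmetry, $A_g\sim A$. In the same way, $g^{-1}A_gg\sim g_i^{-1}Ag_i$. Therefore $g^{-1}Ag\sim g_i^{-1}Ag_i$ for every $g$ in the class. If $g,g'$ are in the class and $u=g'g^{-1}$, it follows that $u^{-1}Au\sim A$, which gives (2).
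\end{proof}

Now let $H$ be as in Theorem~\ref{thm:main}. The given Souslin set meets one of the countably many cosets of $\Gamma_{c_1}$ in a set of positive dimension. Translating by an element of $H$ and using Theorem~\ref{thm:frostman}, we obtain a $(\kappa,m_0)$-diffuse measure $\nu$ with $\supp\nu\subset H\cap\Gamma_{c_1}$. Since $H$ is dense, we can choose a set $S\subset H\cap\Gamma$ of representatives of $\Gamma/\Gamma_{c_1}$. For $k$-tuples $s$ in $S$ and $x$ in $\supp\nu$, define
\[
w_s(x)=(s_1x_1s_1^{-1})\cdots(s_kx_ks_k^{-1})\in H\cap\Gamma.
\]
The number $J=|S|^k$ of these words depends only on $G$. In the rest of this subsection, implied constants depend only on $G$ and $\kappa$.

\begin{lemma}\label{lem:words}
Let $m\ge m_0$, and let $Z$ be a Borel set of $k$-tuples in $\supp\nu$ with $\nu^{\otimes k}(Z)\ge q^{-m}$. Then, for some $s$, the set $w_s(Z)w_s(Z)^{-1}$ contains an $O(m)$-generic tuple.
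\end{lemma}
\begin{proof}
For each $i$, the points of $Z$ whose fiber in the $i$th coordinate direction has $\nu$-mass less than $q^{-m}/(2k)$ form a set of mass at most $q^{-m}/(2k)$. Choose $x\in Z$ outside these $k$ sets. Since $\nu$ is diffuse, we can replace the $i$th entry of $x$ by some $x_i'$ to obtain a point $x^{(i)}\in Z$ such that $y_i=x_i'x_i^{-1}$ satisfies $c_1\le v(y_i)=O(m)$.

By Proposition~\ref{prop:generic}(1) and the choice of $S$, there is $s$ with $(\Ad(s_i)\bar y_i)\in\cK$. We have
\[
u_i:=w_s(x^{(i)})w_s(x)^{-1}=(p_is_i)y_i(p_is_i)^{-1},\qquad p_i=\prod_{l<i}s_lx_ls_l^{-1}\in\Gamma_{c_1}.
\]
By \eqref{eq:linear}, $v(u_i)=v(y_i)$ and $\bar u_i\equiv\Ad(s_i)\bar y_i$ modulo $\varpi^{c_1}$. So $(u_i)$ is $O(m)$-generic.
\end{proof}

\begin{proposition}\label{prop:flatten}
For every $\eta\in(0,1)$, there is $\varepsilon>0$ with the following property. For every $(\kappa,m_0)$-diffuse measure $\mu$ on $\Gamma$, there are $h_1,\dots,h_J\in H\cap\Gamma$ such that
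\[
\mu'=\mu*\delta_{h_1}*\mu*\dots*\delta_{h_J}*\mu
\]
satisfies, for all sufficiently large $n$,
\[
\|\mu'\|_{(n)}^2\le\max\big\{q^{-(d-\eta)n},\ q^{-2\varepsilon n}\|\mu\|_{(n)}^2\big\}.
\]
\end{proposition}
\begin{proof}
Let $\theta=\eta/(4dC_2)$ and $L=\lceil1/\theta\rceil$, and let $j$ be given by Proposition~\ref{prop:generation}. We choose $\varepsilon$ after these constants, so that $C_0(j+1)\varepsilon\le\eta/4$ and the quantities denoted by $O(\varepsilon n)$ below are at most $\theta n$. This choice does not depend on $\mu$.

Since $\|\mu'\|_{(n)}\le\|\mu\|_{(n)}$, we need only consider those $n$ for which
\begin{equation}\label{eq:notflat}
\|\mu\|_{(n)}^2>q^{-(d-\eta)n}.
\end{equation}
For large such $n$, apply Lemma~\ref{lem:classes} in $\Gamma/\Gamma_n$ with $T=q^{\varepsilon n}$, and call the resulting set $\Omega_n$. Let $Z_n$ be the set of tuples $x$ such that the images of all $J$ elements $w_s(x)$ lie in $\Omega_n$. We claim that
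\begin{equation}\label{eq:rare}
\nu^{\otimes k}(Z_n)<q^{-\varepsilon n}
\end{equation}
for all large $n$ satisfying \eqref{eq:notflat}.

Suppose not. By the pigeonhole principle, $Z_n$ has a Borel subset $Z$ of mass at least $T^{-1-C_0J}$ on which each $w_s$ takes values in a single class. By Lemma~\ref{lem:words}, there are a class $\Omega'$ and an $O(\varepsilon n)$-generic tuple $(u_i)$ whose images lie in $\Omega'\Omega'^{-1}$. Let $A$ be the approximate subgroup attached to $\Omega'$. Let $\overline Y\subset\Gamma/\Gamma_n$ consist of $A$, the identity, and the images of the $u_i^{\pm1}$. By Lemma~\ref{lem:classes}(2), $A\overline Y$ is covered by at most $(2k+2)T^{C_0}$ left translates of $A$. Iterating, and using Lemma~\ref{lem:classes}(1) and \eqref{eq:notflat}, we get
\begin{equation}\label{eq:upper}
|\overline Y^j|\le|A\overline Y^j|\le(2k+2)^jT^{C_0j}|A|\le(2k+2)^jq^{(d-3\eta/4)n}.
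\end{equation}

Let $Y\subset\Gamma$ be the preimage of $\overline Y$. A translate of $Y$ has $\mu$-mass at least $T^{-C_0}$, so $Y$ carries a $(\kappa,O(\varepsilon n))$-diffuse measure. Hence Proposition~\ref{prop:generation} applies to $Y$ with $m=\lceil\theta n\rceil$. Since $Lm\ge n$, it gives
\[
|\overline Y^j|\ge q^{d(n-C_2m)}\ge q^{(d-\eta/4)n-dC_2}.
\]
For large $n$, this contradicts \eqref{eq:upper}, and \eqref{eq:rare} is proved.

By \eqref{eq:rare} and the Borel--Cantelli lemma, some tuple $x$ in $\supp\nu$ lies in only finitely many $Z_n$. Let $h_1,\dots,h_J$ be the elements $w_s(x)$. For each large $n$ satisfying \eqref{eq:notflat}, the image of some $h_i$ lies outside $\Omega_n$, and so
\[
\|\mu'\|_{(n)}\le\|\mu*\delta_{h_i}*\mu\|_{(n)}<q^{-\varepsilon n}\|\mu\|_{(n)}.\qedhere
\]
\end{proof}

\subsection{Dense case}\label{sec:dense}
Every continuous irreducible unitary representation of $\Gamma$ is trivial on some $\Gamma_n$, $n\ge c$. The least such $n$ is its \emph{level}.

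\begin{lemma}\label{lem:degree}
For large $n$, every irreducible representation $\pi$ of level $n$ has $\dim\pi\ge q^{n/5}$.
\end{lemma}
\begin{proof}
Let $l=\lfloor n/2\rfloor$. By \eqref{eq:linear}, $\Gamma_{n-l}/\Gamma_n$ is the additive group $\varpi^{n-l}\Lambda/\varpi^n\Lambda$, and $\Gamma$ acts on it through $\Ad$. Its characters are $x\mapsto\psi(\varpi^{-n}\xi(x))$, where $\xi\colon\Lambda\to\oo$ is a linear form taken modulo $\varpi^l$. The set of characters that occur in $\pi$ is $\Gamma$-invariant. Since $\pi$ is non-trivial on $\Gamma_{n-1}$, one of them has $\xi(\Lambda)=\oo$.

By the choice of $c$, there are $y,z\in\Lambda$ with $v(\xi([y,z]))\le c$. For $a\in\varpi^{\lceil l/2\rceil}\oo$, the vector $ay$ lies in $\Gamma$, and
\[
\xi(\Ad(ay)z)\equiv\xi(z)+a\,\xi([y,z])\pmod{\varpi^l}.
\]
So the orbit of $\xi$ has at least $q^{\lfloor l/2\rfloor-c}$ elements, and $\dim\pi\ge q^{\lfloor n/4\rfloor-c}$.
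\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with $\nu$ and apply Proposition~\ref{prop:flatten}, with $\eta=1/10$, a total of $\lceil d/\varepsilon\rceil$ times. Each measure obtained is $(\kappa,m_0)$-diffuse and has compact support in $H\cap\Gamma$. The last one, $\mu$, satisfies $\|\mu\|_{(n)}^2\le q^{-(d-1/10)n}$ for all large $n$. By the Plancherel formula on $\Gamma/\Gamma_n$,
\[
\sum_{\pi\text{ of level }n}\dim\pi\,\|\pi(\mu)\|_{\mathrm{HS}}^2\le[\Gamma:\Gamma_n]\,\|\mu\|_{(n)}^2\le q^{n/10}.
\]
Lemma~\ref{lem:degree} now gives $\|\pi(\mu)\|_{\mathrm{op}}^2\le q^{-n/10}$ for each of these $\pi$. Hence, for large $n$,
\[
\sum_{\pi\text{ of level }n}\dim\pi\,\|\pi(\mu)^3\|_{\mathrm{HS}}^2\le q^{-n/10}.
\]
This is summable in $n$, so $\mu*\mu*\mu$ has a density in $L^2(\Gamma)$. Its support is a compact subset of $H$ of positive Haar measure. By the Steinhaus--Weil theorem, $H$ is open. It is therefore closed, and $H=G$.
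\end{proof}

\begin{remark}\label{rem:pgl}
The Lie algebra of an absolutely almost simple algebraic group is absolutely simple in characteristic $0$, and in characteristic $p>3$ unless the type is $A_{n-1}$ with $p\mid n$. The hypothesis cannot be replaced by simplicity of the algebraic group. For $K=\F_p((t))$, the determinant maps $\PGL_p(K)$ onto the infinite compact group $K^\times/K^{\times p}$. The preimage of a countable dense subgroup is a proper dense Borel subgroup, and it has positive dimension because it contains a root subgroup.
\end{remark}

\subsection{Zariski dense case}\label{sec:zariski}
\begin{theorem}\label{thm:zariski}
Let $\bG$ be a connected semisimple algebraic group over $K$ with absolutely simple Lie algebra. Let $H\subset\bG(K)$ be a Zariski dense subgroup that contains a Souslin set of positive Hausdorff dimension. Then $H$ is closed in $\bG(K)$, and its Hausdorff dimension equals $\dim\bG/[K:F]$ for some closed subfield $F\subset K$ of finite index.
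\end{theorem}
\begin{proof}
Let $L$ be the closure of $H$ in $\bG(K)$. Choose a compact open subgroup $L_0\subset L$ whose Zariski closure is minimal. Every open subgroup of $L_0$ has the same Zariski closure. This closure is therefore normalized by $L$, and hence by $\bG$. Since $L$ is uncountable and $L_0$ has countable index, $L_0$ is infinite. As $\bG$ is absolutely almost simple, $L_0$ is Zariski dense.

The Lie algebra has trivial center, so the map $\bG\to\bG^{\mathrm{ad}}$ is a local analytic isomorphism on $K$-points. The adjoint representation is irreducible because its invariant subspaces are ideals. After shrinking $L_0$, Theorem~\ref{thm:pink} identifies it with an open subgroup of $\bG_0(F)$, where $\bG_0$ is a model of $\bG^{\mathrm{ad}}$ over a closed subfield $F$. The field $F$ is infinite, so it is a local field of finite index in $K$. The normalized absolute values satisfy $|x|_K=|x|_F^{[K:F]}$ for $x\in F$. Thus dimensions of subsets of $L_0$ computed over $K$ are those computed over $F$, divided by $[K:F]$.

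The subgroup $H\cap L_0$ is dense in $L_0$. Since $L_0$ has countable index in $L$, this subgroup contains a Souslin set of positive dimension. Theorem~\ref{thm:main}, applied over $F$, gives $L_0\subset H$. So $H=L$, and $L$ has the same dimension as $L_0$, which is $\dim\bG/[K:F]$.
\end{proof}

\begin{example}
Let $n\ge2$. A Zariski dense Borel subgroup of $\SL_n(\Q_p)$ either has dimension $0$ or is open. If $p\nmid n$, the dimensions of the Zariski dense Borel subgroups of $\SL_n(\F_p((t)))$ are exactly $0$ and the numbers $(n^2-1)/r$, $r=1,2,\dots$. They are attained by $\SL_n(\F_p[t])$ and $\SL_n(\F_p((t^r)))$.
\end{example}

\subsection{Perfect $p$-adic case}\label{sec:perfect}
Let $G$ be a Lie group over $\Q_p$ with $[\g,\g]=\g$. Then $\g$ has finitely many maximal ideals $\mathfrak m_i$, and the quotients $\g/\mathfrak m_i$ are simple. The subgroup $G'\subset G$ that preserves every $\mathfrak m_i$ is open, and the homomorphisms $p_i\colon G'\to\Aut(\g/\mathfrak m_i)$ have surjective differentials.

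\begin{theorem}\label{thm:perfect}
Let $H$ be a dense Souslin subgroup of $G$. If every $p_i(H\cap G')$ has positive Hausdorff dimension, then $H=G$. In particular, if $\g$ is simple, then every proper dense Borel subgroup of $G$ has dimension $0$.
\end{theorem}
\begin{proof}
It suffices to show that $H$ is open. Open subgroups have countable index, so the hypotheses persist if we replace $G$ by an open subgroup and intersect $H$ with it.

If $\g$ is simple, then it is absolutely simple over its centroid $K$, a finite extension of $\Q_p$. The group $G$ is locally isomorphic, through $\Ad$, to the Lie group $\Aut_K(\g)$ over $K$, and Theorem~\ref{thm:main} applies.

In general, we use induction on $\dim\g$, the case $\g=0$ being trivial. Let $\n$ be a minimal non-zero ideal. It is either abelian or a simple direct factor of $\g$. After shrinking, we may assume that $G$ is a uniform pro-$p$ group with a closed normal subgroup $N=\exp(\n\cap\log G)$ \cite[Chapter~9]{DDMS}. We may also assume that $N$ is a direct factor of $G$ if $\n$ is simple. The induction hypothesis for $G/N$ gives $G=HN$.

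Suppose that $\n$ is central. Then $N$ is central, so $H$ contains all commutators of $G$. The differential of $g\mapsto ghg^{-1}h^{-1}$ at $1$ is $I-\Ad(h)$. The images of these differentials, for $h\in G$, span $\g$ because $\g$ is perfect. A product of finitely many of these maps is thus a submersion at the identity, and $H$ is open.

Suppose that $\n$ is not central. By minimality, it meets the center of $\g$ trivially. The group $H\cap N$ is normalized by $N$. This is clear if $N$ is abelian. Otherwise, it holds because the projection of $H$ to the direct factor $N$ is onto, by the simple case. Hence $H\cap N$ is normal in $G=HN$.

If $H\cap N$ were trivial, the inverse of the bijection $H\to G/N$ would be a homomorphism $G/N\to G$ with Souslin graph. It would be continuous, so $H$ would be compact and dense. This would give $H=G\supset N$, a contradiction. So there is $1\ne h\in H\cap N$. The map $g\mapsto ghg^{-1}h^{-1}$ takes values in $H\cap N$, and its differential $I-\Ad(h)$ is non-zero. By minimality, the $\Ad(G)$-translates of its image span $\n$. A product of finitely many conjugates of this map is therefore a submersion to $N$ at the identity. Thus $H\cap N$ is open in $N$, and $H$ has finite index in $G$. Being a non-meager Souslin subgroup, $H$ is open.
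\end{proof}

\begin{remark}
Perfectness is necessary for the conclusion to hold in all groups with Lie algebra $\g$. If $[\g,\g]\ne\g$, then a compact group with this Lie algebra maps onto $\Z_p$. The preimage of $\Z$ is a proper dense Borel subgroup whose image in every simple factor is open.
\end{remark}

\end{document}
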